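\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
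\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title{Rigidity of the $K(n)$-local stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and $n\ge1$, and suppose that $p=2$ or $2p-2<n^2+n$. We prove that every stable model category whose homotopy category is triangulated equivalent to that of $K(n)$-local spectra is Quillen equivalent to $K(n)$-local spectra. We prove the same for $E(n)$-local spectra. Both categories have exotic algebraic models when $2p-2>n^2+n$, so this settles the chromatic rigidity problem at all heights and primes, except for odd primes with $2p-2=n^2+n$.
\end{abstract}

\maketitle

\section*{Introduction}

Spectra act on every stable model category. Barnes and Roitzheim \cite{BR11,BR15} and Guti\'errez and Roitzheim \cite{GR} studied how such actions interact with Bousfield localisation. One motivation for this theory is the rigidity problem. A localisation $L\Sp$ of spectra is \emph{rigid} if every stable model category whose homotopy category is triangulated equivalent to $\Ho(L\Sp)$ is Quillen equivalent to $L\Sp$. The difficulty is that a triangulated equivalence need not respect the action of spectra.

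Schwede proved that $\Sp$ is rigid \cite{Sch07}. At height one and $p=2$, rigidity was proved for $E(1)$-local spectra by Roitzheim \cite{Roi} and for $K(1)$-local spectra by Ishak \cite{Ish}. In the opposite direction, Franke \cite{Fra} proposed exotic algebraic models for $E(n)$-local spectra in the range $2p-2>n^2+n$. After work of Patchkoria \cite{Pat} and Pstr\k{a}gowski \cite{Pst21}, the equivalence was established in this range by Patchkoria and Pstr\k{a}gowski \cite{PP}. Aamb{\o} \cite{Aam} proved the $K(n)$-local version. We know of no published case of rigidity at a height $n\ge2$.

In this paper we show that rigidity holds on the other side of Franke's bound.

\begin{theorem*}
Let $n\ge1$, and suppose that $p=2$ or $2p-2<n^2+n$. Then $L_{K(n)}\Sp$ and $L_{E(n)}\Sp$ are rigid.
\end{theorem*}

For example, at height two both categories are rigid exactly when $p\le3$. At height five they are rigid exactly when $p\le13$. The only pairs $(n,p)$ that we leave undecided are those with $p$ odd and $2p-2=n^2+n$. The first is $(3,7)$.

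The proof has two parts. The first works at every prime: for $n\ge2$, a model is the standard one as soon as the element $\alpha_1$ acts on its sphere with nonzero $e$-invariant. The same element is decisive in \cite{Sch07}, but the induction there uses the connectivity of the sphere. We show instead that a model induces an endofunctor of finite free $BP_*BP$-comodules, and that this functor is an equivalence by a counting argument. In the $K(n)$-local case this needs a Lefschetz property for the formal neighbourhood of the height $n$ point in the moduli of formal groups.

The second part shows that the triangulated structure sees $\alpha_1$. Refining Schwede's work on the $p$-order \cite{Sch13}, we express multiplication by $p$ on certain spectra in terms of $\alpha_1t^{p-2}$, where $t$ is the obstruction to lifting a Morava module modulo $p^2$. We then construct a module on which this class is nonzero. To reach Franke's bound, we use both the stabiliser group and the Lubin--Tate directions.

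\bigskip
Section 1 reviews models, comodules and Morava modules. In Section 2 we prove that a model which detects $\alpha_1$ is standard. Section 3 relates $\alpha_1$ to multiplication by $p$. In Section 4 we construct the required Morava module and prove the theorem.

\section{Review of models and Morava modules}

We fix $p$ and $n\ge2$, and put $q=2p-2$. Spectra are $p$-local. We treat two cases together: $L=L_{K(n)}$ in \emph{Case K}, and $L=L_{E(n)}$ in \emph{Case E}.

\subsection{Models}
A \emph{model} is a stable model category $\C$ with a triangulated equivalence $\Ho(\C)\simeq\Ho(L\Sp)$, which we use to identify the two categories. The underlying $\infty$-category of $\C$ is complete and cocomplete, so it is tensored over spectra. We write $Z\otimes Y$ for this action and put
\[
\Phi(Z)=Z\otimes L\bS .
\]
By \cite[Theorem 5.1]{SS}, $\Phi$ is the derived functor of a left Quillen functor $\Sp\to\C$. If $\Phi$ annihilates the $L$-acyclic spectra, this is also a left Quillen functor on $L\Sp$ \cite[Proposition 3.3.18]{Hir}.

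\subsection{Comodules and Morava modules}
Let $\B$ be the category of $BP_*BP$-comodules concentrated in even degrees, that is, of quasi-coherent sheaves on the moduli stack of formal groups over $\ZZ_{(p)}$. Let $\V\subset\B$ consist of the comodules that are finitely generated and free over $BP_*$. Put $I_m=(p,v_1,\dots,v_{m-1})$, and let $\B_m$ consist of the $I_m$-power torsion comodules. We write $\Prim$ for primitives.

Let $E$ be Morava $E$-theory for the Honda formal group of height $n$ over $k=\FF_{p^n}$. Thus $R=E_0=W(k)[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mm$. The endomorphism ring of the formal group is
\[
\OO=W(k)\langle\Pi\rangle/(\Pi^n=p,\ \Pi a=a^\sigma\Pi),
\]
and $\GG=\OO^\times\rtimes\mathrm{Gal}(k/\FF_p)$. A \emph{Morava module} is an evenly graded $E_*$-module with a semilinear $\GG$-action which is a union of finitely generated continuous subrepresentations. Let $\T$ be the category of $\mm$-power torsion Morava modules. We use the following facts.
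\begin{itemize}
\item[(B1)] $\Prim(BP_*)=\ZZ_{(p)}$, and $\Prim(BP_*/I_m)=\FF_p[v_m]$ for $m\ge1$. The groups $\Ext^1(P,Q)$ with $P,Q\in\V$ are finite. The class $\B_m$ is the hereditary torsion class generated by the even suspensions of $BP_*/I_m$. See \cite{Rav86,HS05a}.
\item[(B2)] $\B$ is the category of additive sheaves on $\V$ for the topology given by the surjections \cite[Theorem 3.2]{Pst23}. In particular $\V$ generates $\B$.
\item[(B3)] The functor $E(n)_*\otimes_{BP_*}-$ identifies $\B/\B_{n+1}$ with the category $\A$ of even $E(n)_*E(n)$-comodules. The functor $N\mapsto\widehat N=E_*\otimes_{BP_*}N$ is exact with the same kernel, and it identifies $\B_n/\B_{n+1}$ with $\T$. See \cite{HS05a,Dev}.
\item[(B4)] For $M\in\V$ and $s<n$, the map $\Ext^s_\B(BP_*,M)\to\Ext^s_\A(E(n)_*,E(n)_*\otimes M)$ is bijective \cite{HS05b,BH}.
\end{itemize}

Multiplication by $1+p$ on formal groups gives a natural automorphism $\psi$ of comodules and of Morava modules. On the degree zero part of a Morava module it is the action of the central element $1+p\in\GG$.

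An object of $\B$ or $\A$ is \emph{pure} if it is concentrated in degrees divisible by $q$. In $\T\subset\A$ this means that $\mu_{p-1}\subset\GG$ acts trivially on the degree zero part of the Morava module. We write $N(1)=\Sigma^{-q}N$.

\subsection{Injective spectra}\label{sec:inj}
The facts in this subsection can be found in \cite{HS99,PP,Rav92}. For an $E(n)$-local spectrum $Y$, let $HY\in\A$ be the even part of $E(n)_*Y$. We call $Y$ pure if $E(n)_*Y$ is concentrated in degrees divisible by $q$.

Let $\M\subset\Ho(L_{E(n)}\Sp)$ be the subcategory of $n$-monochromatic spectra, that is, those with $L_{E(n-1)}Y=0$. It lies in the localising subcategory generated by the finite spectra of type $n$, and $H$ sends it to $\T$. The functor $M_n$ gives an equivalence $\Ho(L_{K(n)}\Sp)\simeq\M$. So in both cases $\M$ is a thick subcategory of $\Ho(\C)$.

Put $E^\vee_*Y=\pi_*L_{K(n)}(E\wedge Y)$. If this has finite length, it equals $E_*M_nY$. If it is finite free, then
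\begin{equation}\label{eq:mono}
E_*\Sigma^nM_nY=E_*/\mm^\infty\otimes_{E_*}E^\vee_*Y.
\end{equation}

Every injective $I\in\A$ is the homology of an \emph{injective spectrum}, also written $I$, with $[Y,I]=\Hom(HY,I)$. Injective objects of $\T$ are injective in $\A$, and multiplication by $p$ is surjective on them. The Hopkins--Ravenel theorem and the finite global dimension of $E(n)_*$ imply that $\Ho(L_{E(n)}\Sp)$ and $\M$ are each generated, as thick subcategories, by the injective spectra they contain.

\section{Models that detect $\alpha_1$}

In Case E, let $\Lambda N=E(n)_*\otimes N\in\A$ and $h(Z)=H\Phi(Z)$. In Case K, let $\Lambda N=\widehat N$, let $h(Z)$ be the even part of $E^\vee_*\Phi(Z)$ for finite $Z$, and extend $h$ to all spectra by colimits. In both cases $h$ is a homological functor which preserves coproducts, with $h(S^{2j})=\Lambda\Sigma^{2j}BP_*$ and $h(S^{2j+1})=0$.

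Let $C\alpha_1$ be the cofibre of $\alpha_1\colon S^{q-1}\to S^0$. At $p=2$ we have $\alpha_1=\eta$.

\begin{definition}
A model \emph{detects $\alpha_1$} if the exact sequence
\[
0\longrightarrow h(S^0)\longrightarrow h(C\alpha_1)\longrightarrow h(S^q)\longrightarrow0
\]
does not split.
\end{definition}

\begin{theorem}\label{thm:recognition}
Let $n\ge2$ and let $p$ be any prime. If $\C$ detects $\alpha_1$, then $\Phi$ induces a Quillen equivalence between $L\Sp$ and $\C$.
\end{theorem}

\subsection{A Lefschetz property}

\begin{lemma}\label{lem:lef}
Let $1\le m\le n-1$, and let $N$ be a finite iterated extension of even suspensions of $BP_*/I_m$. Then $\Prim(N)\to\widehat N^{\GG}$ is bijective.
\end{lemma}

\begin{proof}
The map is injective by (B3), since $N$ has no nonzero subcomodule in $\B_{n+1}$. A large $p$-power $v$ of $v_m$ acts on $N$ as an injective comodule map.

Suppose first that $m=n-1$. Let $\GG'$ be the extended stabiliser group of height $m$. The universal formal group over $k((u_m))$, the fraction field of $R/I_m$, has height $m$. It therefore determines a $\GG'$-Galois algebra $B$ over $k((u_m))$, which contains $\FF_{p^m}$ and has a commuting action of $\GG$.

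We claim that $B^\GG=\FF_{p^m}$. By a theorem of Gross \cite{Gro}, $B$ is totally ramified over each field factor of $\FF_{p^m}\otimes k((u_m))$. So $B$ is a union of products of local fields, with ring of constants $\FF_{p^m}\otimes k$. The group $\OO^\times$ acts continuously on each of these fields and fixes the constants. Suppose that it fixes a nonconstant element. The field is finite over the closed subfield generated by this element and the constants, so an open subgroup of $\OO^\times$ acts trivially on $k[[u_m]]$. This subgroup then acts faithfully on the formal group over $k((u_m))$. That is impossible, since the endomorphism ring of the latter has rank at most $m^2<n^2$. Hence $B^{\OO^\times}=\FF_{p^m}\otimes k$, and the claim follows.

Let $M$ be a comodule killed by $I_m$ on which $v_m$ is invertible. It corresponds to a semilinear representation $V$ of $\GG'$ over $\FF_{p^m}$, with $\Prim_0(M)=V^{\GG'}$ and $\widehat M_0=(B\otimes V)^{\GG'}$. The claim gives $\Prim(M)=\widehat M^\GG$. Applying this to extensions of $v_m^{-1}BP_*/I_m$ by $M$ shows that $\Ext^1(BP_*,M)\to H^1(\GG;\widehat M_0)$ is injective. By the five lemma, these two statements pass to iterated extensions, and so to $v^{-1}N$.

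An invariant element of $\widehat N$ is therefore a primitive $x$ of $v^{-1}N$. The image of $x$ in $v^{-1}N/N$ generates a subcomodule in $\B_{n+1}$. This is zero, because $v^{-1}N/N$ is a union of iterated extensions of suspensions of $BP_*/I_n$. So $x\in N$.

For $m<n-1$ we use downward induction. The lemma holds for each $N/v^j$, and $\widehat N=\lim_j\widehat N/v^j$. In any fixed degree $\Prim(N/v^j)=\Prim(N)$ for large $j$, since $N$ is bounded below.
\end{proof}

In Case K, for the rest of this section, we tensor $BP_*$, $BP_*BP$ and all $BP$-homology groups with $\ZZ_p$. This tensors the morphism groups of $\V$ with $\ZZ_p$. It does not change the isomorphism classes in $\V$, the groups $\Ext^1$ between them, or the category $\T$.

\begin{proposition}\label{prop:ff}
Let $P,Q\in\V$.
\begin{itemize}
\item[(i)] $\Hom(P,Q)\to\Hom(\Lambda P,\Lambda Q)$ is bijective.
\item[(ii)] If all generators of $P$ have higher degree than all generators of $Q$, then $\Ext^1(P,Q)\to\Ext^1(\Lambda P,\Lambda Q)$ is bijective.
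\end{itemize}
\end{proposition}

\begin{proof}
Put $M=\Hom_{BP_*}(P,Q)\in\V$. Case E is (B4). In Case K, Lemma~\ref{lem:lef} gives
\[
\Prim_0(M/p^r)=H^0(\GG;\widehat M_0/p^r),
\]
and the limit over $r$ is (i). In (ii), $M$ has no generator of degree zero, so $\psi-1$ is invertible on $\widehat M_0[1/p]$. Hence $H^*(\GG;\widehat M_0)$ is killed by a power of $p$. For large $r$, the Bockstein identifies the two sides of the displayed equality with the two groups in (ii).
\end{proof}

\subsection{The functor induced on comodules}
For $P\in\V$, let $P^{(r)}$ be the subcomodule generated by the elements of degree at most $r$, and let $\overline P=P/(v_1,v_2,\dots)$. Then $P^{(r)}/P^{(r-2)}=\Sigma^rBP_*\otimes\overline P_r$. A short sequence in $\V$ with zero composite is exact if and only if the sequence of the groups $\overline P$ is exact. We call a spectrum \emph{even} if it is bounded below, of finite type, and has only even cells.

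\begin{lemma}\label{lem:T}
There is an additive functor $T\colon\V\to\V$, linear over the ground ring and commuting with $\Sigma^2$, with natural isomorphisms $\overline{TP}\cong\overline P$ and $\Lambda T(BP_*Z)\cong h(Z)$ for finite even $Z$. In particular, $T$ preserves and reflects exact sequences.
\end{lemma}

\begin{proof}
We first work over $\ZZ_{(p)}$. The even comodules that are $BP_*$-free, bounded below and of finite type form an exact category. It has enough injectives, namely sums of suspensions of $BP_*BP$. These are the homologies of wedges of even suspensions of $BP$, and $BP_*$ is fully faithful on such wedges. So $h$ defines an additive functor on these injectives. Let $T^0,T^1,\dots$ be its right derived functors.

The functor $h$ sends cofibre sequences of even spectra to short exact sequences. Applying it to the canonical Adams--Novikov resolution of an even spectrum $Z$ gives $T^0(BP_*Z)=h(Z)$ and $T^i(BP_*Z)=0$ for $i>0$. Every object of $\V$ is an iterated extension of suspensions of $BP_*$. Hence the higher $T^i$ vanish on $\V$, and $T^0$ is exact on $\V$. In Case K we extend $T^0|_\V$ linearly over $\ZZ_p$.

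By Proposition~\ref{prop:ff}(ii) and induction on $r$, we have $T^0P\cong\Lambda TP$ for some $TP\in\V$, compatibly with the filtrations by the $P^{(r)}$. By Proposition~\ref{prop:ff}(i), $T$ is a functor. The filtration quotients give the natural isomorphism $\overline{TP}\cong\overline P$.
\end{proof}

\begin{lemma}\label{lem:ext}
If $\C$ detects $\alpha_1$, then $T$ is injective on $\Ext^1(\Sigma^rBP_*,BP_*)$ for all $r$.
\end{lemma}

\begin{proof}
This group is finite. It is zero for $r\le0$, and for $r>0$ its $p$-torsion is $\Prim_r(BP_*/p)$. So it suffices to show that $TP_j$ does not split for $j\ge1$, where $P_j\subset BP_*BP$ is spanned by $1$ and $(\eta_R(v_1^j)-v_1^j)/p$. The primitive $\eta_R(v_1^j)$ defines a map $s_j\colon\Sigma^{jq}BP_*\to P_j$ of degree $p$ on the top generator.

Let $w$ be the endomorphism of $h(BP)$ induced by the self-map $v_1$ of $BP$, and let $1\in h(BP)$ come from the unit. The image in $h(BP)$ of the primitive $Ts_j$ is $w^j(1)$.

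Since $P_1=BP_*C\alpha_1$, the extension $TP_1$ does not split. Write $Ts_1=cv_1\cdot1+px$, where $x$ lifts the top generator and $c$ is a scalar. If $p$ divided $c$, then $Ts_1/p$ would be a splitting. So $c$ is a unit, and $w(1)\equiv cv_1\cdot1$ modulo $p$. As $w$ is $\Lambda BP_*$-linear,
\[
w^j(1)\equiv c^jv_1^j\cdot1\pmod p .
\]
The element $1$ generates a free direct summand of the module $h(BP)$, so $w^j(1)$ is not divisible by $p$. But if $TP_j$ were split, then $Ts_j$ would be $p$ times the splitting, because $\Prim_{jq}(BP_*)=0$.
\end{proof}

\begin{proposition}\label{prop:auto}
If $\C$ detects $\alpha_1$, then $T$ extends to an autoequivalence of $\B$ which preserves each $\B_m$. For all spectra $Z$ there is a natural isomorphism
\[
\Lambda T(BP_{\mathrm{ev}}Z)\cong h(Z),
\]
where $BP_{\mathrm{ev}}$ denotes the even part of $BP_*$.
\end{proposition}

\begin{proof}
On pairs of suspensions of $BP_*$, the functor $T$ is bijective on $\Hom$ and injective on $\Ext^1$. By the five lemma, the same holds for all pairs in $\V$. So $T$ is injective on isomorphism classes. It preserves the graded rank, and by the finiteness of $\Ext^1$ there are only finitely many isomorphism classes of each graded rank. Hence $T$ is an autoequivalence of $\V$. It preserves and reflects surjections, so by (B2) it extends to an autoequivalence of $\B$.

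We have $T(BP_*/p)\cong BP_*/p$. If $T(BP_*/I_m)\cong BP_*/I_m$, then by (B1) the self-map $v_m$ is sent to a nonzero multiple of itself. So $T(BP_*/I_{m+1})\cong BP_*/I_{m+1}$. By induction and (B1), $T$ and its inverse preserve each $\B_m$.

For even $r$ we have $BP_rZ=\colim_j[\Sigma^rD(BP^{(j)}),Z]$, and the duals $D(BP^{(j)})$ of the skeleta are finite and even. The Yoneda lemma therefore gives
\[
BP_{\mathrm{ev}}Z=\int^{Z'}[Z',Z]\otimes BP_*Z',
\]
where the coend is over finite even spectra $Z'$. Since $\Lambda T$ preserves colimits, we obtain a natural map
\[
\Lambda T(BP_{\mathrm{ev}}Z)=\int^{Z'}[Z',Z]\otimes h(Z')\longrightarrow h(Z).
\]
Both sides are homological and preserve coproducts, and the map is an isomorphism on all spheres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
By (B3), $T$ induces autoequivalences of $\A$ and $\T$. In Case E, let $\mathcal D=\Ho(L\Sp)$. Proposition~\ref{prop:auto} says that $H\Phi\cong TH$ on $\mathcal D$, and that $\Phi$ annihilates the $E(n)$-acyclic spectra.

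In Case K, let $\mathcal D=\M$, and identify $\Ho(\C)$ with $\M$. For finite $Z$ of type at least $n$, Proposition~\ref{prop:auto} shows that $E^\vee_*\Phi(Z)$ has finite length, so $H\Phi(Z)=h(Z)$. By passing to colimits,
\begin{equation}\label{eq:loc}
H\Phi(Z)\cong\Lambda T(BP_{\mathrm{ev}}Z)
\end{equation}
for every $Z$ in the localising subcategory generated by these finite spectra. So again $H\Phi\cong TH$ on $\mathcal D$.

In both cases $\Phi$ sends the injective spectrum $I\in\mathcal D$ to the injective spectrum $TI$, and $[Y,\Sigma^iI]\to[\Phi Y,\Sigma^i\Phi I]$ is bijective for all $Y\in\mathcal D$. The injective spectra generate $\mathcal D$ as a thick subcategory. Hence $\Phi|_{\mathcal D}$ is fully faithful. Its essential image is thick and contains the injective spectra, so it is an equivalence.

It remains to see that in Case K the functor $\Phi$ annihilates every $K(n)$-acyclic spectrum $Z$. Let $F$ be finite of type $n$. By \eqref{eq:loc}, $\Phi(F)=\Phi(L_{E(n)}F)$, and this generates $\Ho(\C)$. Also $DF\wedge Z$ is $E(n)$-acyclic, so \eqref{eq:loc} gives
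\[
[\Phi F,\Phi Z]_*=[L\bS,\Phi(DF\wedge Z)]_*=0 .
\]
Thus $\Phi(Z)=0$. Every spectrum is $L$-equivalent to an object of $\mathcal D$, so the induced Quillen functor on $L\Sp$ is a Quillen equivalence.
\end{proof}

\section{Multiplication by $p$ and the action of $\alpha_1$}

In this section $p$ is odd.

\subsection{A formula for multiplication by $p$}
Schwede \cite{Sch13} used coherent actions of the Moore spectrum to show that $\alpha_1$ governs multiplication by $p$ on iterated cones of objects $X/p$. We need an exact formula. Suspensions of maps are omitted from the notation.

\begin{lemma}\label{lem:top}
Work in a cocomplete stable $\infty$-category with $p$-local mapping spectra. Let $K_0=X_0/p$. For $1\le j\le p-2$, let $f_j\colon X_j\to K_{j-1}$ be a map with $[\Sigma X_j,K_{j-1}]=0$. Suppose that $f_j$ extends over $X_j/p$, and let $K_j$ be the cofibre of this unique extension. Let
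\[
\partial_0\colon K_0\to\Sigma X_0,\qquad\partial_j\colon K_j\to\Sigma X_j/p\to\Sigma^2X_j,\qquad c\colon X_0\to K_{p-2}
\]
be the evident maps. Then, for some $u\in\ZZ_{(p)}^\times$,
\[
p\cdot\mathrm{id}_{K_{p-2}}=u\cdot c\circ\alpha_1\circ\partial_0f_1\partial_1\cdots f_{p-2}\partial_{p-2}.
\]
\end{lemma}

\begin{proof}
Write $Y[j]$ for the shift of a filtered or graded object $Y$ by $j$ in weight, and $\overline Y$ for the associated graded object. Let $A$ be the free $E_2$-algebra in filtered spectra on a null-homotopy of $p\colon\bS[1]\to\bS$. Then $\overline A$ is the free $E_2$-algebra on $S^1$ in weight one. By Cohen's calculation \cite{CLM},
\[
\overline A_0=S^0,\quad\overline A_1=S^1,\quad\overline A_w=0\ \text{ for }1<w<p,\quad\overline A_p=S^{2p-2}/p,
\]
and the higher weights have cells in dimensions at least $2p-1$. In particular $A_w=\bS/p$ for $1\le w<p$. The colimit of $A$ is $H\FF_p$ by the Hopkins--Mahowald theorem \cite[Theorem 4.18]{MNN}. So the bottom cell of $\overline A_p$ is attached to $\bS/p$ along a unit multiple of $\alpha_1$.

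\emph{Step 1.} Define $\overline A$-modules $Q^{p-1}=\overline A[p-1]$ and, for $0\le a\le p-2$,
\[
Q^a=\mathrm{cofib}\bigl(\Sigma Q^{a+1}\to\overline A[a]\bigr),
\]
where the map is the identity of $S^1$ in weight $a+1$. This makes sense by downward induction. Indeed, $Q^a$ is obtained from $\overline A[a]$ by attaching free cells in the weights $w$ with $a<w<p$, and it vanishes in those weights. So if a module $M$ also vanishes in those weights, maps $Q^a\otimes X\to M$ correspond to maps $X\to M_a$. For $a\ge1$ we have $Q^a_p=S^{2(p-a)-1}$, and the identity of $M_a$ gives
\[
\mu_a\colon\Sigma^{2(p-a)-1}M_a\longrightarrow M_p .
\]

The spectrum $Q^0_p$ is the cofibre of a map $\nu\colon S^{2p-2}=\Sigma Q^1_p\to\overline A_p$. The augmentation $Q^0\to\bS$ is an equivalence in weights below $p$, and $\bS\otimes_{\overline A}Q^0$ vanishes in weight $p$. Hence $Q^0_p=\Sigma^{-1}(\bS\otimes_{\overline A}\bS)_p$. This bar construction is the free $E_1$-algebra on $S^2$ in weight one \cite[Section 5.2]{Lur}, so $Q^0_p=S^{2p-1}$. Therefore $\nu$ is a unit multiple of the inclusion of the bottom cell.

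\emph{Step 2.} Put $Y^0=A\otimes X_0$. Suppose that $Y^{j-1}$ is a filtered $A$-module which is constant with value $K_{j-1}$ in the weights $j,\dots,p-1$. Let $Y^j$ be the cofibre of the map $A[j]\otimes X_j\to Y^{j-1}$ given by $f_j$. In the weights $j+1,\dots,p-1$ this map is an extension of $f_j$ over $X_j/p$. So $Y^j$ is constant with value $K_j$ in those weights. The projection $K_j\to\overline Y^j_{j+1}$ is $\partial_j$, and $\overline Y^j_p=\overline A_p\otimes X_0$ for all $j\le p-2$.

Write $\mu_{j+1}$ for the operation of Step 1 on $\overline Y^j$. Then $\mu_1=\nu\otimes X_0$. For $j\ge1$, the graded map $\overline A[j]\otimes X_j\to\overline Y^{j-1}$ is given by $\partial_{j-1}f_j$ and factors through $Q^j\otimes X_j$. Taking cofibres gives a map $\Sigma^2Q^{j+1}\otimes X_j\to\overline Y^j$, which in weight $j+1$ is the identity of $\Sigma^2X_j$ up to sign. In weight $p$ we obtain
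\[
\mu_{j+1}=\pm\mu_j\circ\partial_{j-1}f_j .
\]

\emph{Step 3.} Let $Y=Y^{p-2}$ and $K=K_{p-2}$. The identity of $K$ gives a map $A[p-1]\otimes K\to Y$. In the weights $p-1$ and $p$, it maps the cofibre sequence $K\to K/p\to\Sigma K$ to the cofibre sequence $K\to Y_p\to\overline Y_p$, by $\mu_{p-1}\partial_{p-2}$ on the third terms. So $\pm p\cdot\mathrm{id}_{\Sigma K}$ is the composite of $\mu_{p-1}\partial_{p-2}$ with the boundary map $\overline Y_p\to\Sigma K$. By naturality along $Y^0\to Y$, the composite of $\nu\otimes X_0$ with this boundary map is a unit multiple of $c\circ\alpha_1$. The formula now follows from Step 2.
\end{proof}

We shall apply the lemma in the opposite category. There $X/p$ is replaced by the fibre $X[p]$ of $p$, cofibres are replaced by fibres, and all maps are reversed.

\subsection{Two natural classes}\label{sec:classes}
Let $\T/p$ be the category of objects of $\T$ killed by $p$. From now on, $\Ext$ groups of such objects are taken in $\T/p$. Its injectives are the objects $I[p]$ with $I$ injective in $\T$.

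Let $N\to J^\bullet$ be a resolution in $\T/p$ whose terms have flat lifts over $\ZZ/p^2$, and whose differentials lift to maps $d$. Then $d^2=p\tau$, and $\tau$ is a chain map on $J^\bullet$. Its class
\[
t\in\Ext^2(N,N)
\]
is the Eisenbud operator \cite{Eis}. It is independent of the choices, commutes with all Yoneda products, and is the obstruction to lifting $N$ to a flat object over $\ZZ/p^2$. The same definition applies to modules equivariant for a subgroup of $\GG$.

For a pure injective $I\in\T$, put $\Theta(I)=H(C\alpha_1\otimes I)$, using the action on $\C$. There is a natural exact sequence
\begin{equation}\label{eq:theta}
0\longrightarrow I\longrightarrow\Theta(I)\longrightarrow\Sigma^qI\longrightarrow0 .
\end{equation}
A map $S^q\to C\alpha_1$ of degree $p$ on the top cell gives a natural map $s\colon\Sigma^qI\to\Theta(I)$ lifting $p$. Using injective resolutions, we extend $\Theta$, \eqref{eq:theta} and $s$ to all pure objects of $\T$. For pure $Y\in\M$ we then have $\Theta(HY)=H(C\alpha_1\otimes Y)$, as one sees by mapping $Y$ to an injective resolution.

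For pure $N\in\T/p$, the extension $\Theta(N)$ defines a class
\[
\alpha_\C\in\Ext^1(N,N(1)),
\]
which commutes with Yoneda products up to sign. For the standard model we denote this class by $\alpha_1$. It is obtained by tensoring $N$ with $BP_*C\alpha_1$.

\begin{lemma}\label{lem:psi}
If $\C$ does not detect $\alpha_1$, then $\alpha_\C$ is divisible by $\psi-1$ on every pure $N\in\T/p$.
\end{lemma}

\begin{proof}
On pure objects killed by $p$, the map $s$ gives a natural transformation $v\colon\Sigma^qN\to N$. We first show that $v=v_1\varphi(\psi-1)$ for a power series $\varphi$ over $\FF_p$.

By taking limits, $v$ acts naturally on the Morava modules $\widehat P/p$ for pure $P\in\V$. By Lemma~\ref{lem:lef}, it acts naturally on the comodules $P/p$. So $v/v_1$ is a natural endomorphism of the comodules $v_1^{-1}P/p$. By change of rings at height one, these form a full additive subcategory of the finite $\FF_p[[\psi-1]]$-modules. An endomorphism of such a module that commutes with all its endomorphisms is a polynomial in $\psi-1$. These polynomials are compatible, by naturality on direct sums, and they give $\varphi$. The equality $v=v_1\varphi(\psi-1)$ holds on $P/p\subset v_1^{-1}P/p$. It therefore holds on all pure objects of $\T/p$, since by (B2) and (B3) these are quotients of sums of the $\widehat P/p$.

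By the hypothesis and \eqref{eq:mono}, the extension $\Theta(E_*/\mm^\infty)$ splits. As $E_q^\GG=0$, the map $s$ is $p$ times the splitting. So $v$ vanishes on $(E_*/\mm^\infty)[p]$. On this module $\psi=1$ and $v_1\ne0$, so $\varphi(0)=0$. Thus $v=(\psi-1)v'$ for a natural transformation $v'$.

Finally, for injective $I$ the map $s$ induces an isomorphism
\[
\Theta(I)\cong(I\oplus\Sigma^qI)/\{(-vx,x):x\in\Sigma^qI[p]\}.
\]
The same formula with $v'$ defines an extension of functors $\Theta'$, and $\Theta$ is the pushout of $\Theta'$ along $\psi-1$.
\end{proof}

\subsection{Comparison of models}

\begin{proposition}\label{prop:compare}
Let $N\in\T/p$ be pure, of injective dimension at most $q-1$ in $\T/p$. Then $t^{p-2}\alpha_1=u\,t^{p-2}\alpha_\C$ in $\Ext^{q-1}(N,N(1))$ for some $u\in\FF_p^\times$.
\end{proposition}

\begin{proof}
Let $H_iY$ be the pure part of $H(\Sigma^{-i}Y)$. Then $[Y,\Sigma^iI]=\Hom(H_iY,I)$ for pure injective $I$, and $H_{i-q}Y=\Sigma^qH_iY$. Choose pure injectives $I^0,\dots,I^{q-1}$ in $\T$ and maps $d\colon I^i\to I^{i+1}$ such that the $J^i=I^i[p]$ form a resolution of $N$. Write $d^2=p\tau$. We use the same letters for the corresponding spectra.

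\emph{Step 1.} Let $Y_j$ be the fibre of $d\colon I^{2j}\to I^{2j+1}$, so that $Y_j[p]$ is the fibre of $J^{2j}\to J^{2j+1}$. Put $X_0=Y_0$ and $X_j=\Sigma^{1-2j}Y_j$ for $1\le j\le p-2$. We construct spectra $K_j$ with towers whose layers are the $\Sigma^{-i}J^i$ for $0\le i\le2j+1$, consecutive layers being attached by $d$. Their only homology, with degrees taken modulo $q$, will be
\[
H_0K_j=N,\qquad H_{-2j-1}K_j=\coker(J^{2j}\to J^{2j+1}).
\]

Start with $K_0=Y_0[p]$. Given $K_{j-1}$, the groups $H_{-2j}K_{j-1}$ and $H_{-2j-1}K_{j-1}$ vanish, because $2j+1<q$. Hence
\[
[K_{j-1},\Sigma^{-1}X_j]=0,\qquad[K_{j-1},X_j]=\Hom(H_{1-2j}K_{j-1},H_0Y_j).
\]
Let $f_j\colon K_{j-1}\to X_j$ be induced by $d\colon J^{2j-1}\to J^{2j}$. It lifts uniquely to $X_j[p]$, and we let $K_j$ be the fibre of the lift. The last spectrum $K=K_{p-2}$ is pure, with $HK=N$.

\emph{Step 2.} These data lie in the triangulated category $\M$. So we may apply Lemma~\ref{lem:top} to the opposites of both $L\Sp$ and $\C$. Let $a,a'\colon K\to\Sigma^{1-q}K$ be the two actions of $\alpha_1$. Put
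\[
c\colon K\to Y_0,\qquad\gamma=\partial_{p-2}f_{p-2}\cdots\partial_1f_1\partial_0\colon\Sigma^{1-q}Y_0\to K .
\]
Both $\gamma ca$ and $\gamma ca'$ are unit multiples of $p\cdot\mathrm{id}_K$. Thus $\gamma cx=0$, where $x=a-ua'$ for some unit $u$.

The $e$-invariant of $x$ is, up to sign, the image in $\Ext^1_\T$ of $\alpha_1-u\alpha_\C$. Comparing $K\to I^0$ with the triangle defining $Y_0$ shows that $cx$ factors as
\[
K\xrightarrow{\ z\ }I^1(1)\longrightarrow\Sigma^{1-q}Y_0,
\]
where $z\colon N\to J^1(1)$ is a cocycle representing $\pm(\alpha_1-u\alpha_\C)$.

Since $d\circ d=\tau\circ p$, the maps $d$ and $\tau$ define a morphism from the arrow $p\colon I^{2j-1}\to I^{2j-1}$ to the arrow $d\colon I^{2j}\to I^{2j+1}$. The induced map of fibres $J^{2j-1}\to Y_j$ is determined by its effect on homology. So it is the restriction of $f_j$ to the last layer of $K_{j-1}$. It follows that $f_j\partial_{j-1}\colon Y_{j-1}\to Y_j$ restricts to $\pm\tau\colon\Sigma^{-1}I^{2j-1}\to\Sigma^{-1}I^{2j+1}$. Therefore $\pm\gamma cx$ is the composite
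\begin{equation}\label{eq:comp}
K\xrightarrow{\ \tau^{p-2}z\ }I^{q-1}(1)\longrightarrow\Sigma^{1-q}J^{q-1}\longrightarrow K .
\end{equation}

\emph{Step 3.} For a pure injective $I$ and $J=I[p]$, we have
\[
[K,\Sigma^{-i}J]=0\ \text{ for }1\le i\le q-2,\qquad[K,\Sigma^{1-q}J]=\Hom(N,J(1)).
\]
The fibre of the last map in \eqref{eq:comp} has layers $\Sigma^{-i-1}J^i$ for $0\le i\le q-2$. Since \eqref{eq:comp} is zero, the composite of its first two maps lifts to this fibre. By the vanishing above, it lifts further to the layer $\Sigma^{1-q}J^{q-2}$. Hence $\tau^{p-2}z\colon N\to J^{q-1}(1)$ factors through $d\colon J^{q-2}(1)\to J^{q-1}(1)$. This says that $t^{p-2}(\alpha_1-u\alpha_\C)=0$.
\end{proof}

\section{Rigidity}

The following result supplies the module to which we apply Proposition~\ref{prop:compare}. Put $D=n^2+n-1$.

\begin{proposition}\label{prop:module}
Let $p$ be odd with $2p-2<n^2+n$. There are a pure $N\in\T/p$ and a class $z\in\Ext^{D-q+1}(N,N)$ such that $\psi=1$ on $N$, the injective dimension of $N$ in $\T/p$ is at most $D$, and $\alpha_1t^{p-2}z\ne0$.
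\end{proposition}

We build $N$ from a thickened point of Lubin--Tate space and a representation of a congruence subgroup. Until the proposition is proved, we assume its hypothesis and put
\[
i=\min\Bigl(n-2,\frac{p-3}2\Bigr),\qquad j=p-2-i .
\]

\subsection{The congruence subgroup}
Let $U=1+p\OO$, a uniform pro-$p$ group of dimension $n^2$. Its quotient $\overline U$ by $1+p\ZZ_p$ is also uniform. Put $\fl=k\otimes_{\FF_p}\OO/p$ and $\overline\fl=\fl/k\cdot1$. By Lazard \cite{Laz}, $U$ and $\overline U$ are Poincar\'e duality groups, and
\[
H^*(U;k)=\textstyle\bigwedge^*\fl^\vee,\qquad H^*(\overline U;k)=\bigwedge^*\overline\fl^\vee .
\]
Commutators in $U$ satisfy
\begin{equation}\label{eq:comm}
(1+pa,1+pa')\equiv(1+p[a,a'])^p\pmod{p^3\OO}.
\end{equation}
So the Bockstein of $f\in\fl^\vee$ is the $2$-form $\beta f(a,a')=\pm f([a,a'])$; see \cite[Section 3.9]{NSW}.

Let $\T_U$ be the category of $\mm$-power torsion $R$-modules with a discrete semilinear action of $U$, and put $\overline R=R/p$. For $N$ of finite length there is a multiplicative spectral sequence
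\begin{equation}\label{eq:ss}
H^s(U;\Ext^r_{\overline R}(N,N'))\Longrightarrow\Ext^{s+r}_{\T_U/p}(N,N').
\end{equation}
Its $E_2$-term vanishes unless $s\le n^2$ and $r\le n-1$. Hence all objects of $\T_U/p$ have injective dimension at most $D$, and $\Ext^D$ is the corner term $E_2^{n^2,n-1}$.

\begin{lemma}\label{lem:action}
\begin{itemize}
\item[(i)] $U$ acts trivially on $E_*/(p,\mm^{p+1})$.
\item[(ii)] There are coordinates $R=W(k)[[x_1,\dots,x_{n-1}]]$ and forms $\lambda_2,\dots,\lambda_{n-1}\in\overline\fl^\vee$ such that $u_1$ is a unit multiple of $x_1$ modulo $(p,\mm^2)$, and
\[
(1+pa)x_l\equiv p\lambda_l(a)x_1\pmod{(p^2,x_1^2,x_2,\dots,x_{n-1})}\qquad(l\ge2).
\]
The $\lambda_l$ vanish on $\Pi^{n-1}\fl$ and are linearly independent on the span of $\Pi,\dots,\Pi^{n-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Drinfeld's rigidity argument \cite{Kat}. Over $\overline R/\mm^{p+1}$, the series $[p]$ is a formal sum of $u_1x^p,u_2x^{p^2},\dots,x^{p^n}$, so it kills every series with coefficients in $\mm$. If $\tilde a$ is any power series lifting $a\in\OO$, then $[p]\circ\tilde a$ is therefore an endomorphism lifting $pa$, with zero derivative. Thus $1+pa$ lifts to a strict automorphism.

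For (ii), let $\mathbb D$ be the Dieudonn\'e module of the Honda formal group and $\ell\subset\mathbb D/p$ the Hodge line. The element $\Pi$ acts on $\mathbb D/p$ as a regular nilpotent with kernel $\ell$. The tangent space of $\overline R$ is $\ft=\Hom(\ell,(\mathbb D/p)/\ell)$. Each $a\in\OO$ induces an endomorphism $\overline a$ of $\ft$ through the Lie algebra action. We have $\overline1=0$, the endomorphism $\overline\Pi$ is regular nilpotent, and $\overline{\Pi^l}=\overline\Pi^l$. Multiples of $\Pi^{n-1}$ act by zero. Choose a basis $e,\overline\Pi e,\dots,\overline\Pi^{n-2}e$ of $\ft$.

Lift $\ell$ to a line in $\mathbb D/p^2$. By Grothendieck--Messing theory \cite{Mes}, there are coordinates $x_l$, dual to this basis, that identify $R/(p^2,(x)^2)$ equivariantly with the first order neighbourhood of the lifted line in $\mathbb P(\mathbb D/p^2)$. The element $1+pa$ fixes this line and acts on its tangent space by $1\pm p\overline a$. This gives the congruence, with $\lambda_l(a)=\pm x_l(\overline ae)$, and the two properties of the $\lambda_l$.

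Finally, the line spanned by $u_1$ in $\ft^\vee$ is stable under $1+\Pi$. The only such line is spanned by $x_1$.
\end{proof}

\subsection{Representations that do not lift}
For a finite-dimensional representation $V$ of $\overline U$ over $k$, let $t_V\in\Ext^2_{\overline U}(V,V)$ be the obstruction to lifting $V$ to $W(k)/p^2$.

\begin{lemma}\label{lem:V}
There are $V$ and $\chi\in\Ext^*_{\overline U}(V,V)$ such that $\tr(\chi t_V^l)=0$ for $0\le l\le p-2$ with $l\ne j$, and
\[
\lambda_2\cdots\lambda_{i+1}\tr(\chi t_V^j)
\]
is a nonzero form of top degree on $\overline\fl$.
\end{lemma}

\begin{proof}
\emph{The case $p\ge5$.} Here $n\ge3$, so $i\ge1$ and $j\le p-3$. Put $\rho=(n^2-n)/2$. We claim that $j\le\rho-1$. If $i=n-2$, then $j=p-n$. The even number $n^2+n$ exceeds $2p-2$ and cannot equal $2p$, so $n^2+n\ge2p+2$, which is the claim. Otherwise $j=(p-1)/2\le n-2\le\rho-1$.

Let $f(\sum a_l\Pi^l)=\mathrm{Tr}_{k/\FF_p}(a_{n-1})$ and $\omega=\beta f$. The form $\omega$ pairs the coefficients of $\Pi^l$ and $\Pi^{n-1-l}$, and
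\[
f([a\Pi^l,b\Pi^{n-1-l}])=\mathrm{Tr}\bigl((a-a^{\sigma^{-1}})b^{\sigma^l}\bigr).
\]
So its radical is spanned by $1,\Pi,\dots,\Pi^{n-1}$, and its rank is $2\rho$. By Lemma~\ref{lem:action}, $\omega$ still has rank $2\rho$ on the common kernel of $\lambda_2,\dots,\lambda_{i+1}$, and $f$ is nonzero there. Hence $\lambda_2\cdots\lambda_{i+1}f\omega^j\ne0$. This form has degree at most $n^2-3$, so its product with some $g\in\overline\fl^\vee$ is nonzero.

Write $j=m+m'$ with $0\le m,m'\le(p-3)/2$. Put $f'=f+\delta g$ and $\omega'=\beta f'$, where $\delta\in k$. The form
\begin{equation}\label{eq:form}
\lambda_2\cdots\lambda_{i+1}ff'\omega^m(\omega')^{m'}
\end{equation}
is a nonzero polynomial in $\delta$ of degree less than $p$. We choose $\delta$ so that it does not vanish.

Let $V_1=k[\varepsilon]/\varepsilon^{m+1}$, with $y\in\overline U$ acting by $\exp(f(y)\varepsilon)$. Lifting the values of $f$ gives $t_{V_1}=\pm\varepsilon\omega$. Since $2m+2\le p$, the same formula defines an action on $k[\varepsilon]/\varepsilon^{2m+2}$. This is a self-extension of $V_1$, with class $\chi_1$ say. It deforms $\varepsilon$ to first order by the operator that sends $\varepsilon^m$ to $1$ and kills the other monomials. So $\tr(\chi_1\varepsilon^l)$ is $\pm f$ for $l=m$, and zero otherwise. Define $V_2$ and $\chi_2$ in the same way from $f'$ and $m'$.

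Put $V=V_1\otimes V_2$. Then $t_V=t_{V_1}\otimes1+1\otimes t_{V_2}$. So $\tr((\chi_1\otimes\chi_2)t_V^l)$ vanishes for $l\ne j$, and for $l=j$ it is a unit multiple of $ff'\omega^m(\omega')^{m'}$. We take $\chi$ to be the product of $\chi_1\otimes\chi_2$ with a form complementary to \eqref{eq:form}.

\emph{The case $p=3$.} Here $i=0$ and $j=1$. It is enough to find a two-dimensional $V$ with trivial determinant that does not lift. For then $t_V$ is a nonzero class with coefficients in $\mathfrak{sl}(V)$, and Poincar\'e duality provides a traceless $\chi$.

For $n\ge3$, let $f(\sum a_l\Pi^l)=a_{n-1}\in k$. For $n=2$, let $f(a_0+a_1\Pi)=a_1+\zeta a_1^3$, where $\zeta\in\FF_9$ satisfies $\zeta^4=-1$. Let $1+3a$ act on $V=k^2$ by $1+f(a)\varepsilon$, where $\varepsilon$ is the upper triangular elementary nilpotent matrix.

Suppose that this action lifts modulo $9$, and that $1+3a$ acts by $1+\tilde f(a)\varepsilon+3B(a)$, where $\tilde f(a)$ lifts $f(a)$. Let $b(a)\in k$ be the lower left entry of $B(a)$. The cube of this matrix is $1+3(f(a)+f(a)^2b(a))\varepsilon$. The lift kills ninth powers, so \eqref{eq:comm} gives
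\[
f(a)[\varepsilon,B(a')]-f(a')[\varepsilon,B(a)]=\bigl(f(c)+f(c)^2b(c)\bigr)\varepsilon,\qquad c=[a,a'].
\]
The diagonal entries show that $b=\kappa f$ for a constant $\kappa$. So if $f(a)=0$, there is a constant $\kappa_a$ such that
\[
f(c)+\kappa f(c)^3=\kappa_af(a')\quad\text{for all }a'.
\]

If $n\ge3$, take $a=y\Pi$ with $y\in k$, and $a'=\Pi^{n-2}$. Then $f(c)=y-y^{\sigma^{n-2}}$ takes at least nine values. All of them would be roots of $X+\kappa X^3$, which is impossible.

If $n=2$, take $a=\iota$ with $\iota^2=-1$, and $a'=y\Pi$. Then $f(c)=2\iota(y-\zeta y^3)$ and $f(c)^3=2\iota\zeta^3f(a')$. So $y-\zeta y^3$ would be a constant multiple of $y+\zeta y^3$ on $\FF_9$, which is false.
\end{proof}

\subsection{The module}

\begin{proof}[Proof of Proposition~\ref{prop:module}]
Let $J=(x_1^{i+2},x_2,\dots,x_{n-1})$ and $N_0=\overline R/J$. Since $2(i+2)\le p+1$, we have $\mm^{p+1}\subset J^2$ in $\overline R$. By Lemma~\ref{lem:action}(i), $U$ acts trivially on $\overline R/J^2$, and $N_0(1)\cong N_0$. Hence the $E_2$-term of \eqref{eq:ss} for the pair $(N_0,N_0)$ is
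\[
N_0\otimes\textstyle\bigwedge^*(\xi_1,\dots,\xi_{n-1})\otimes\bigwedge^*\fl^\vee,
\]
where the $\xi_l$ are dual to the given generators of $J$. Each $\xi_l$ lifts to a class in $\Ext^1(N_0,N_0)$, given by a pushout of the equivariant extension $\overline R/J^2$.

As an $R$-module, $N_0$ has the flat lift $R/(p^2,J)$. So $t$ has positive filtration in \eqref{eq:ss}. Its image in $H^1(U;\Ext^1_{\overline R}(N_0,N_0))$ is, up to sign, the cocycle comparing this lift with its translates under $U$. This image is $\sum_lc_l\xi_l$ with $c_l\in N_0\otimes\fl^\vee$. For $l\ge2$, the value $c_l(a)$ is the element of $N_0$ with $(1+pa)x_l=pc_l(a)$ in $R/(p^2,J)$. By Lemma~\ref{lem:action}(ii),
\[
c_l\equiv x_1\lambda_l\pmod{x_1^2}.
\]
Also $c_l(1)=0$, since the centre acts trivially on $R$.

The class $\alpha_1$ on $N_0$ is the element of $N_0\otimes\fl^\vee$ given by the cocycle $y\mapsto(yv_1-v_1)/p$. The central element $1+p$ acts on $E_q$ by $(1+p)^{\pm(p-1)}$. So $\alpha_1(1)$ is a unit multiple of $u_1$, and hence of $x_1$, in $N_0$.

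Take $V$ and $\chi$ from Lemma~\ref{lem:V}, and put
\[
N_1=N_0\otimes_kV,\qquad z=\xi_1\xi_{i+2}\cdots\xi_{n-1}\otimes\chi .
\]
Tensoring resolutions shows that $t=t_{N_0}\otimes1+1\otimes t_V$ on $N_1$. So the partial trace of $\alpha_1t^{p-2}z$ over $V$ is
\[
\pm\binom{p-2}{j}\alpha_1\,t_{N_0}^{\,i}\,\xi_1\xi_{i+2}\cdots\xi_{n-1}\tr(\chi t_V^j).
\]
This class has degree $1+2i+(n-1-i)+(n^2-1-i)=D$. In the corner term of \eqref{eq:ss} it is a unit multiple of
\[
\alpha_1\,c_2\cdots c_{i+1}\tr(\chi t_V^j)\cdot\xi_1\cdots\xi_{n-1}.
\]
Contract this with $1\in\fl$. Only the factor $\alpha_1$ contributes, and we obtain a unit multiple of
\[
x_1^{i+1}\lambda_2\cdots\lambda_{i+1}\tr(\chi t_V^j)\cdot\xi_1\cdots\xi_{n-1}.
\]
This is nonzero, since $N_0=k[x_1]/x_1^{i+2}$. Thus $\alpha_1t^{p-2}z\ne0$ on $N_1$.

Let $\mu_{p-1}$ act trivially on $N_1$, and let $N$ be its coinduction from $\mu_{p-1}\times U$ to $\GG$. Then $N$ is pure and $\psi=1$ on $N$. Coinduction is exact, preserves injectives, and is compatible with $t$ and $\alpha_1$. It is injective on $\Ext$ groups, because a module is naturally a summand of the restriction of its coinduction. So $N$ and the image of $z$ have the required properties.
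\end{proof}

\subsection{Proof of the theorem}

\begin{theorem}\label{thm:detect}
Let $n\ge2$. If $p=2$ or $2p-2<n^2+n$, then every model detects $\alpha_1$.
\end{theorem}

\begin{proof}
Let $p=2$ and $X=L\bS$, and consider the triangle
\[
X\xrightarrow{\ 2\ }X\xrightarrow{\ \iota\ }X/2\xrightarrow{\ \partial\ }\Sigma X .
\]
Let $\eta,\eta'\colon\Sigma X\to X$ be the actions of the Hopf map in $L\Sp$ and in $\C$. The relation $2\cdot\mathrm{id}=\iota\eta\partial$ on the Moore spectrum gives $\iota\eta\partial=\iota\eta'\partial$ on $X/2$. So $\iota(\eta-\eta')$ is divisible by $2$. Hence the $e$-invariants of $\eta$ and $\eta'$ have the same image in $\Ext^1(\Lambda\Sigma^2BP_*,\Lambda BP_*/2)$, which is killed by $2$. By Proposition~\ref{prop:ff}(ii), the $e$-invariant of $\eta$ generates $\Ext^1(\Lambda\Sigma^2BP_*,\Lambda BP_*)=\ZZ/2$. So this image is nonzero, and $\C$ detects $\eta$.

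Let $p$ be odd, and take $N$ and $z$ from Proposition~\ref{prop:module}. Put $r=D-q+1$, and let $N'$ be the $r$th cosyzygy of $N$ in a pure injective resolution in $\T/p$. Then $N'$ has injective dimension at most $q-1$. The class $z$ factors through the canonical class $c\in\Ext^r(N',N)$. Therefore
\[
c\circ t^{p-2}\alpha_1\ne0\quad\text{in }\Ext^D(N',N(1)).
\]
Suppose that $\C$ does not detect $\alpha_1$. By Proposition~\ref{prop:compare} and Lemma~\ref{lem:psi}, applied to $N'$, this class is divisible by $\psi-1$. But $\psi-1$ is natural and vanishes on $N(1)$. This is a contradiction.
\end{proof}

For $n\ge2$, the theorem of the introduction follows from Theorems~\ref{thm:recognition} and~\ref{thm:detect}. For $n=1$ its hypothesis forces $p=2$, and the result is due to Roitzheim \cite{Roi} and Ishak \cite{Ish}.

\begin{rmk}
Suppose that $2p-2>n^2+n$. The equivalences of \cite[Theorem 8.13]{PP} and \cite{Aam} hold for homotopy $(2p-2-n^2-n)$-categories. By parity, they hold for homotopy $2$-categories. A homotopy $2$-category determines the suspension and the Toda brackets, and these determine the exact triangles \cite{Hel}. So the equivalences are triangulated. The algebraic models are $\ZZ$-linear, so $\alpha_1$ acts trivially on them, and they are not Quillen equivalent to $L\Sp$. Thus neither localisation is rigid in this range.

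If $p$ is odd and $2p-2=n^2+n$, then $\alpha_1t^{p-2}$ itself lies in the top degree $D$, and our construction does not apply. We do not know whether rigidity holds in this case.
\end{rmk}

\end{document}
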